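\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\eps}{\varepsilon}

\title{A $(46/35+\eps)$-approximation for graph-TSP\\ on subquartic and general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Newman proved that the M\"omke--Svensson algorithm approximates graph-TSP within $25/18$ on graphs of maximum degree four. For general graphs the best known factor is $89/64$. We give a deterministic algorithm with factor $46/35+\eps$, where $46/35<1.3143$, on all connected graphs. This is below the barrier of $4/3$ imposed by the subtour relaxation.

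The algorithm first computes an Eulerian cover that is almost as short as an optimal tour and has at least five edges in every component. If the cover has few components, they are cheap to connect. If it has many, we use them to shorten a tour sampled in the manner of M\"omke and Svensson.
\end{abstract}

\section{Introduction}

An instance of \emph{graph-TSP} is a connected unweighted graph $G=(V,E)$ on $n$ vertices. A \emph{tour} is a connected spanning multigraph, made of copies of edges of $G$, in which all degrees are even. We seek a tour with the fewest edges and write $\OPT$ for its size. Graph-TSP contains the standard instances on which the integrality gap of the subtour relaxation tends to $4/3$. These instances have maximum degree three, so no comparison with that relaxation can give a smaller factor, even under a degree bound.

\subsection{Earlier work on graph-TSP}

Oveis Gharan, Saberi and Singh \cite{OSS} were the first to improve on Christofides' factor $3/2$ \cite{Chr} for all graphs. M\"omke and Svensson \cite{MS} obtained $1.461$, Mucha \cite{Muc} lowered the bound for their algorithm to $13/9$, and Seb\H{o} and Vygen \cite{SV} reached $7/5$. The current record, $89/64\approx1.3906$, is due to Gupta, Sohrabi and Tun\c{c}el \cite{GST}.

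For subquartic graphs (maximum degree four), Newman \cite{New} proved the factor $25/18\approx1.3889$. Better factors are known under additional connectivity assumptions \cite{GST}. For subcubic graphs, Wigal and Yoo \cite{WY} recently improved the factor $4/3$ of \cite{MS} to $17/13$, and for cubic graphs $5/4$ is known \cite{WYY}.

\subsection{The approach of M\"omke and Svensson}

A bridgeless graph has a random even subgraph that contains each edge with probability $2/3$. M\"omke and Svensson connect such a sample by adding doubled edges. They save on these additions by prescribing pairs of adjacent edges, at least one of which is always sampled. On a 2-connected subcubic graph this gives a tour of length at most $4n/3$. Vertices of larger degree cause a loss, which is the quantity bounded in \cite{MS,Muc,New}.

\subsection{Our contribution}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, a deterministic polynomial-time algorithm finds, in any connected graph, a tour of length at most $(46/35+\eps)\OPT$.
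\end{theorem}

This lowers the factor in Newman's theorem and removes the degree bound. The algorithm is a new one, and its guarantee is necessarily relative to $\OPT$ and not to the subtour relaxation. Its first ingredient is the following result.

\begin{theorem}\label{thm:cover}
For every fixed $\eps>0$ and every connected graph with $n$ large enough, one can find in polynomial time a spanning multigraph $Q$ with at most $\OPT+\eps n$ edges and all degrees even, in which every component has at least four vertices and at least five edges.
\end{theorem}

Connecting $Q$ costs two edges per component, which already gives the factor $7/5+\eps$. For a second tour, we choose edges between the components and sample as above. Each component can be traversed in a way adapted to the sample. We show that the resulting gains outweigh the loss at vertices of large degree. The first tour gets worse as the number of components grows, while the second gets better.

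Several ideas come from earlier work. Wigal and Yoo \cite{WY} go below $4/3$ by balancing a tour derived from a matching problem against a second tour. Van Zuylen \cite{vZ} contracts short cycles to gain in the M\"omke--Svensson bound. Making the shortest ears pendant is central in \cite{SV}, and our preprocessing adapts the contractible subgraphs of \cite{GGJ}. Noguchi and Terao \cite{NT} showed that local search is an approximation scheme for maximum 2-matchings without triangles and squares; see \cite{BGKN} for the weighted triangle-free problem. We need, and prove, a version with arbitrary bounded costs on the degrees.

\subsection{Organization}

Section~\ref{sec:prelim} contains the preprocessing and the results we quote. Section~\ref{sec:cover} proves Theorem~\ref{thm:cover}. Section~\ref{sec:sample} bounds the sampled tour for a given choice of edges between components, and Section~\ref{sec:choose} makes that choice. Section~\ref{sec:combine} proves Theorem~\ref{thm:main}.

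\section{Preliminaries}\label{sec:prelim}

Put $\alpha=46/35$. We write $d_M$ for the degree vector of an edge set $M$, and $\|\cdot\|$ for the $\ell_1$-norm. Recall that $n\le\OPT\le2n$.

\subsection{Reduced graphs}

Let $K\subsetneq V$ induce a connected graph, with $|K|\ge2$. A vertex of $K$ is a \emph{boundary} vertex if it has a neighbor outside $K$, and \emph{interior} otherwise.
\begin{itemize}
\item $\inn(K)$ is the least size of a multiset of edges of $G[K]$ in which each interior vertex has even degree and is connected to a boundary vertex.
\item $\out(K)$ is the maximum, over even sets $T$ of boundary vertices, of the least size of a connected spanning multigraph in $G[K]$ whose set of odd-degree vertices is $T$.
\end{itemize}
Every tour has at least $\inn(K)$ edges inside $K$, so $\OPT(G/K)\le\OPT(G)-\inn(K)$. Every tour of $G/K$ extends to a tour of $G$ with at most $\out(K)\le2(|K|-1)$ more edges.

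Fix $\eps$, and let $n_0$ be a sufficiently large constant depending on $\eps$.

\begin{definition}
The graph $G$ is \emph{reduced} if
\begin{enumerate}[(R1)]
\item it is 2-vertex-connected and $n\ge2n_0$;
\item every $K$ as above with $|K|\le n_0+9$ has $\out(K)>\alpha\,\inn(K)$;
\item deleting a connected set of at most nine vertices never splits the remaining vertices into two nonadjacent sets that both have size at least $n_0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:reduce}
If tours of length $\alpha\OPT+\eps n$ can be found in polynomial time in reduced graphs, then tours of length $\alpha\OPT+2\eps n$ can be found in polynomial time in all connected graphs.
\end{lemma}

\begin{proof}
Let $f(n)=0$ for $n<n_0$, and $f(n)=2\eps(n-1)-16\ge\eps n$ otherwise. If $n_1+n_2\le n+1$, then $f(n_1)+f(n_2)\le f(n)$, with $16$ to spare when $n_1,n_2\ge n_0$. We obtain the bound $\alpha\OPT+f(n)$ recursively. Graphs with $n<2n_0$ are solved exactly. At a cut vertex we solve the two sides separately; their optima add up. If $K$ violates (R2), we contract it. If a set violates (R3), we contract it and solve the two sides of the resulting cut vertex. This contraction does not increase $\OPT$, and undoing it costs at most $16$ edges. There are $O(n)$ recursive calls.
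\end{proof}

\begin{fact}\label{fact:in}
\begin{enumerate}[(a)]
\item $\inn(K)$ is at least the number of interior vertices plus the number of components they induce.
\item Let $G$ be reduced and $|K|\le n_0+9$. Suppose $K$ has exactly two boundary vertices, joined in $G[K]$ by a path of length $d$. For $d=2,3,4$ we have $|K|\le7,10,13$, respectively.
\end{enumerate}
\end{fact}

\begin{proof}
After identifying the boundary vertices, the edges meeting an interior component $I$ form a connected Eulerian multigraph on $|I|+1$ vertices. This gives (a). For (b), a multiset attaining $\inn(K)$ can be made connected, with either parity at the boundary, by adding the path or at most one doubled edge. Hence $\out(K)\le\inn(K)+d$. By (a) and (R2), $|K|-1\le\inn(K)<35d/11$.
\end{proof}

\subsection{Restricted 2-matchings}

An edge set in a simple graph is \emph{restricted} if it has maximum degree at most two and no cycle of length three or four.

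A \emph{step} from $x$ to $y$ in $\mathbb Z^V$ is a signed unit vector $s$ with $\|y-x-s\|=\|y-x\|-1$. Let $h:\mathbb Z^V\to\mathbb R\cup\{\infty\}$ be finite on a finite nonempty set. It is \emph{M-convex} (on a constant-parity jump system) if, for all $x,y$ in that set and every step $s$ from $x$ to $y$, there is a step $t$ from $x+s$ to $y$ with
\[
h(x+s+t)+h(y-s-t)\le h(x)+h(y).
\]
Adding a linear function preserves this property. The \emph{indicator} of a set is $0$ on the set and $\infty$ elsewhere.

\begin{theorem}\label{thm:jump}
\begin{enumerate}[(a)]
\item {\rm\cite{KST}} The degree vectors of the restricted sets of a simple graph form a constant-parity jump system. Equivalently, by a lemma of Geelen (see {\rm\cite{Mur}}), their indicator is M-convex.
\item {\rm\cite{KMT}} If $h_1$ and $h_2$ are M-convex, so is their convolution $x\mapsto\min_y\,(h_1(y)+h_2(x-y))$.
\end{enumerate}
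\end{theorem}

\subsection{Sampling even subgraphs}

We use the sampling step of \cite{MS} in the following form.

\begin{lemma}\label{lem:sample}
Consider a bridgeless multigraph. At each vertex, let some disjoint nonempty sets of incident edges be given, none of which is a cut. In polynomial time one can compute a distribution on even subgraphs $X$ such that each edge is in $X$ with probability $2/3$, and each given set meets $X$ in an odd number of edges with probability $2/3$. A given set of size two always meets $X$.
\end{lemma}

\begin{proof}
Move each given set to a new vertex, joined to the old vertex by a new edge. The graph stays bridgeless, since no given set is a cut. Replace every vertex by a cycle to get a bridgeless cubic graph. Its perfect matching polytope contains the all-$1/3$ vector, which can be decomposed into perfect matchings in polynomial time (see \cite{MS}). Take their complements and contract back. Each new edge records the parity of its set. If two edges each have probability $2/3$, and exactly one is present with probability $2/3$, then they are never both absent.
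\end{proof}

\section{A cover without small components}\label{sec:cover}

Local search will give a cover in which a few vertices have the wrong parity. Correcting even two such vertices can be expensive if $G$ has long thin parts. We therefore solve those parts separately.

\subsection{Local search}

\begin{lemma}\label{lem:local}
Fix $\delta>0$ and an integer $\Lambda\ge1$. Let $\Gamma$ be a simple graph with a function $g_v:\{0,1,2\}\to\{0,\dots,\Lambda\}$ at each vertex, and put $g(M)=\sum_v g_v(d_M(v))$. In polynomial time one can find a restricted $M$ such that every restricted $N^*$ satisfies
\[
g(M)\le g(N^*)+\delta(|M|+|N^*|).
\]
\end{lemma}

\begin{proof}
Compute a restricted $M$ that cannot be improved by changing at most $\ell$ edges. Here $\ell$ is a large constant depending only on $\delta$ and $\Lambda$.

Assume first that each component of $M$ has at most $b$ vertices, for a constant $b$. Let $\theta=\min\{\delta/6,1\}$, and choose a restricted $N\subseteq M\cup N^*$ minimizing
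\[
\Phi(N)=g(N)+\theta\|d_N-d_M\|+\theta|N\setminus M|.
\]
We will show that $d_N=d_M$. This gives $g(M)\le\Phi(N^*)\le g(N^*)+\frac\delta2(|M|+|N^*|)$.

Suppose that $d_N(v)\ne d_M(v)$, choosing $v$ with difference one if possible. Work in the graph $M\cup N$ and call the edges of $N\setminus M$ \emph{blue}. Measure the length of a path by its number of blue edges. A ball of bounded radius then has bounded size. Let $U$ be the ball of radius $R=\lceil4\Lambda/\theta\rceil$ around $v$, and put $\beta=\lceil4|U|(\Lambda+1)/\theta\rceil$. By the choice of $N$,
\begin{equation}\label{eq:blue}
\text{a restricted $N'\subseteq M\cup N$ with $\|d_{N'}-d_N\|\le4|U|$ omits at most $\beta$ blue edges.}
\end{equation}
Let $A$ consist of the edges of $N$ inside the ball of radius $R+2\beta+1$ around $v$. Then $d_A=d_N$ within distance $R+2\beta$ of $v$.

\medskip\noindent\emph{An exchange between $M$ and $A$.}
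Let $P$ be the set of vertices of $U-v$ at which $d_M$ and $d_N$ differ by two. Let $\tilde g$ be a sum of affine functions, one for each vertex $u$, agreeing with $g_u$ at $d_M(u)$ and $d_N(u)$. Add $\tilde g$ to the indicator of Theorem~\ref{thm:jump}(a) for the graph $M\cup A$. Convolve the result with the indicator of $\{0,2\}^P\times\{0\}$, which is M-convex (take $t=s$).

Apply the exchange inequality of this convolution to $d_M$ and $d_A$, with all coordinates in $P$ replaced by $2$, and to the step $s$ at $v$. We obtain a step $t$ at a vertex $w\notin P$ and restricted sets $M',A'\subseteq M\cup A$. Their degrees lie in $\{0,2\}$ on $P$, equal $d_M+s+t$ and $d_A-s-t$ elsewhere, and satisfy
\begin{equation}\label{eq:exch}
\tilde g(M')+\tilde g(A')\le\tilde g(M)+\tilde g(A).
\end{equation}
Both $|M'\setminus M|\le|A|$ and $\|d_{M'}-d_M\|$ are bounded. So we can choose $\ell$ such that $|M\triangle M'|\le\ell$, and then $g(M')\ge g(M)$.

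\medskip\noindent\emph{Transferring the exchange to $N$.}
Let $\Delta=d_{A'}-d_A$. Start from $N$. While the current set differs in degree from $A'$ at a vertex of $U$, use Theorem~\ref{thm:jump}(a) in $M\cup N$ to take two steps toward $d_{A'}$, the first at that vertex. This happens at most $2|U|$ times. Call the final set $N'$.

If the two steps are at different vertices, the symmetric difference of the old and new sets contains a path between these vertices. By \eqref{eq:blue}, the path has at most $2\beta$ blue edges. Thus every step is taken at a vertex where $d_A=d_N$, and hence where $d_{A'}-d_N=\Delta$. At the end, $d_{N'}-d_N$ agrees with $\Delta$ on $U$. Outside $U$ the vector $\Delta$ has norm at most one, and both vectors have even sum. Therefore $d_{N'}-d_N=\Delta$ and $d_A(w)=d_N(w)$.

It follows that $d_{M'}$ and $d_{N'}$ lie coordinatewise between $d_M$ and $d_N$, and that \eqref{eq:exch} holds with $N,N'$ in place of $A,A'$. Also $\|d_{N'}-d_M\|<\|d_N-d_M\|$.

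If $w\in U$, then either $w=v$, or $d_M$ and $d_N$ differ by one at both $v$ and $w$. In both cases $\tilde g=g$ on $M'$ and $N'$. So $g(N')\le g(N)$ and $\Phi(N')<\Phi(N)$. If $w\notin U$, then $\tilde g$ and $g$ can disagree only at $v$ and $w$, so $g(N')\le g(N)+4\Lambda$. The odd-degree vertices of $N\triangle N'$ are $v$ and $w$, so $N'$ omits more than $R$ blue edges. Again $\Phi(N')<\Phi(N)$, a contradiction.

\medskip\noindent\emph{Long components.}
In general, choose $O(|M|/b)$ vertex-disjoint four-edge subpaths of $M$, with edge set $X$, such that the components of $M\setminus X$ have at most $b$ vertices. Delete from $\Gamma$ the set $X$ and all edges outside $M$ that meet these subpaths. Adding $X$ to a restricted set $F$ of the remaining graph keeps it restricted. Hence $M\setminus X$ is locally optimal there for the cost $g(F\cup X)$. The surviving part of $N^*$ has cost at most $g(N^*)+O(\Lambda|M|/b)$. Apply the first case with $b$ large.
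\end{proof}

\subsection{Separating the thin parts}

In this subsection and the next, $O(\cdot)$ hides absolute constants only.

\begin{lemma}\label{lem:tubes}
For each $\delta\in(0,1)$ there is a constant $D$ with the following property. Given a connected graph with $n\ge D$, one can find in polynomial time an integer $1\le r\le D$, a nonempty set $Z\subseteq V$, and disjoint subsets of $V\setminus Z$, called \emph{tubes}, such that:
\begin{enumerate}[(i)]
\item $|Z|=O(\delta n)$, and $G[Z]$ has $O(\delta n/r)$ components;
\item the outside neighbors of a tube lie in two disjoint connected subsets of $Z$, its \emph{ends}, and the tube and its ends have size at most $D$;
\item in the graph $G_0$ left by deleting the tubes, every vertex is within distance $r$ of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
If nonnegative numbers $a_1,a_2,\dots$ sum to at most $n$, then $ia_i\le\eta n$ for some $i\le\lceil e^{1/\eta}\rceil$, by comparison with the harmonic series. We use this twice. Put $W_0=\lceil e^{1/\delta}\rceil$.

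Grow a tree from one vertex by repeatedly adding a shortest path from the tree to a farthest vertex. The lengths of these paths do not increase. The $i$th new vertex of a path has distance exactly $i$ from the preceding tree. Let $N(i)$ count the paths longer than $i$. Since $\sum_iN(i)\le n$, there is a bounded $r\ge1$ with $rN(r)\le\delta n/W_0$. Keep only the paths longer than $r$. Every vertex is then within distance $r$ of the tree. Assign each vertex to a nearest tree vertex along a breadth-first forest.

Put $s=2r+1$. Divide the new vertices of each path into consecutive \emph{windows} of $s$ vertices, the last possibly shorter. The initial vertex is a window by itself. The \emph{cell} of a window is the connected set of vertices assigned to it. For some $W\le W_0$, at most $\delta n/(Ws)$ cells have more than $Ws$ vertices. The following windows are \emph{bad}:
\begin{itemize}
\item those whose cell has more than $Ws$ vertices;
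\item the initial vertex, and the first four windows and the last window of each path;
\item those within distance $2s$ of a vertex at which some path was attached.
\end{itemize}
Two vertices on different paths, both beyond the first four windows, are more than $4s$ apart. So each attachment vertex accounts for at most five further bad windows. Altogether there are $O(\delta n/(Ws))$ bad windows when $n$ is large.

An edge between two cells yields two tree vertices at distance at most $s$. If these lie on the same path, their windows are consecutive. Otherwise the later vertex is in the first window of its path, and the earlier one is within distance $2s$ of that path's attachment vertex. In that case both windows are bad.

In each maximal run of windows that are not bad, mark the first, the last, and every $\lceil W/\delta\rceil$th one. This marks $O(\delta n/(Ws))$ windows. Let $Z$ be the union of the bad windows and the cells of the marked windows. A tube is the union of the cells strictly between two successive marked windows of a run. Its ends are the cells of those two windows. Properties (i)--(iii) follow.
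\end{proof}

\subsection{Proof of Theorem~\ref{thm:cover}}

Apply Lemma~\ref{lem:tubes}. Let $O$ be an optimal tour and $O_0$ its restriction to $G_0$.

For each tube, consider the multisets of edges incident with it in which each tube vertex has even degree and is connected to an end. Such a multiset meets the two ends with the same parity. Find a smallest one of each parity by enumeration. Then select one per tube, with minimum total size, so that the selected edges meet each component of $G_0$ an even number of times. This is a minimum-weight even subgraph problem, with a vertex for each component of $G_0$ and an edge for each tube, so it is solvable in polynomial time \cite{EJ}. The tour $O$ gives a feasible selection. We therefore use at most $|O|-|O_0|$ edges.

Form $\Gamma$ by taking $2n$ copies of each vertex of $G_0$ and joining copies of adjacent vertices. For each vertex outside $Z$, call one copy \emph{principal}. A copy of a vertex outside $Z$ is \emph{defective} if it has degree one, or if it is principal and has degree zero. The cost of a copy is its degree, plus $\lambda=\lceil r/\delta\rceil$ if it is defective.

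Cut an Euler circuit of $O$ at every visit to $Z$. The pieces in $G_0$ lift to disjoint paths of $\Gamma$ with no defective copy, of total cost $2|O_0|$. Lemma~\ref{lem:local} thus gives a restricted $M$, with $j$ defective copies, such that
\[
2|M|+\lambda j\le2|O_0|+\delta(|M|+|O_0|).
\]
Hence $|M|\le|O_0|+O(\delta n)$ and $rj=O(\delta n)$.

Take the image of $M$ in $G$ together with the edges selected for the tubes. Each odd-degree vertex lies in $Z$ or has a defective copy, and each component of $G_0$ contains an even number of them. By (iii), the components of $G[Z]$ within one component of $G_0$ can be merged, one at a time, by paths of length at most $2r+1$. Each vertex with a defective copy can be joined to $Z$ by at most $r$ edges. By (i), we obtain a forest with $O(\delta n)$ edges, and adding a suitable subset of it makes all degrees even.

Only $O(\delta n)$ components of the resulting multigraph contain a vertex of $Z$, a vertex with a defective copy, or an edge just added. Enlarge each of them by at most three doubled edges until it has at least four vertices and five edges. Every other component is a nonempty union of images of cycles of $M$, so it has at least five edges.

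Finally, suppose a component has at most three vertices. If it contains a triangle, replace it by that triangle. Otherwise it is bipartite and has at least six edges, and we replace it by a doubled spanning tree. Either way we save at least two edges, with which we attach it to another component. Choosing $\delta$ small completes the proof. \qed

\section{The sampled tour}\label{sec:sample}

From now on $G$ is reduced, and $Q$ is given by Theorem~\ref{thm:cover} with $\eps/2$ in place of $\eps$. We call the vertex sets of its components \emph{nodes}. Let $q$ be their number. We assume $q\ge2$, since otherwise $Q$ is the required tour.

\subsection{Nodes and fillings}

For a node $C$, let $L=L(C)=|C|$, and let $L+z(C)$ be the number of edges of $Q$ in $C$. Thus
\[
L\ge4,\qquad z(C)\ge0,\qquad L+z(C)\ge5.
\]
We omit the argument $C$ when it is clear. Shortcutting an Euler circuit gives an auxiliary cycle on $C$, its \emph{rim}. A rim edge $e$ stands for a walk in $G[C]$ of length $1+x(e)$, and the numbers $x(e)\ge0$ sum to $z(C)$.

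Consider a multigraph of rim edges and edges of $G$. Its \emph{weight} is its number of edges plus the sum of $x(e)$ over the rim edges of odd multiplicity. If it is connected and spans a union $K$ of nodes, it can be converted into a connected spanning multigraph in $G[K]$ that has the same degree parities and size at most this weight. Indeed, discard parallel copies in pairs, expand the remaining rim edges, and reconnect by doubled edges of $G[K]$. The last step uses no more edges than were discarded.

For an even set $T\subseteq C$, a \emph{$T$-filling} is a connected spanning multigraph on $C$ whose set of odd-degree vertices is $T$. The rim is an $\emptyset$-filling of weight $L+z$. If $J$ is a nonempty $T$-join in the rim, double the edges of $J$ and delete both copies of one of them. This gives a $T$-filling of weight
\begin{equation}\label{eq:fill}
L+z+|J|-2-x(J).
\end{equation}
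For distinct $u,v\in C$, let $p(u,v)$ be the least weight of a $\{u,v\}$-filling if $L\le14$. If $L>14$, let it be the smaller value of \eqref{eq:fill} over the two arcs from $u$ to $v$. Define
\[
\gamma(u,v)=3L-4+2z-2p(u,v).
\]
This integer has the parity of $L$, and each arc $J$ from $u$ to $v$ gives
\begin{equation}\label{eq:gamma}
\gamma(u,v)\ge L-2|J|+2x(J).
\end{equation}

\begin{definition}
A pair of distinct vertices of a node is \emph{proper} if $\gamma\ge2$, and \emph{improper} otherwise. An improper pair in a node with even $L$ is a \emph{tie}.
\end{definition}

By \eqref{eq:gamma}, an improper pair has rim distance $\lfloor L/2\rfloor$, and $x$ vanishes on its shortest arcs. So a tie consists of opposite vertices in a node with $z=0$ and $L\ge6$. Any three vertices of a node contain a proper pair.

\subsection{Credits}

Let $H$ be a multiset of edges of $G$ between distinct nodes that forms a 2-edge-connected multigraph on the nodes. Put $k=|H|-q+1$.

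Divide the edges of $H$ at a node $C$ into \emph{parts}, according to the component of $H-C$ that they enter. Each part has at least two edges. A set of edges at $C$ is a cut of $H$ exactly when it is a union of parts. A part is \emph{open} if its edges do not all end at the same vertex of $C$. The ends in $C$ of the edges of open parts are the \emph{ports} of $C$.

\begin{definition}
The \emph{credit} $\kappa(C)$ is the largest value allowed by the following rules.
\begin{enumerate}[(K1)]
\item $0$ always; $1$ if $L$ is odd; $L-4$ if there are no ports.
\item $2$ if two ports form a proper pair, or if $L\ge6$ and there are at least two open parts.
\item $\min\{3,\gamma(u,v)\}$ for ports $u,v$, if there is only one open part and it has at most three edges.
\item $3$ if $L$ is even and there is a set $W$, either a single vertex or a tie, such that: exactly one edge $f$ of the open parts ends outside $W$; its end forms a proper pair with each vertex of $W$; and its part has at least three edges.
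\item $3$ if there are exactly two open parts, the ends of the first form a tie, and the second has at least three edges, all but one of which have the same end.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:sample}
Given $H$, one can find in polynomial time a tour of length at most
\[
\frac43(n-1)+\sum_Cz(C)+\frac13\Big(2k-\sum_C\kappa(C)\Big).
\]
\end{theorem}

\begin{proof}
Choose a rule attaining the credit of each node. Keep the rim of every node that uses (K2) and has at least four ports. Contract all other nodes. Together with $H$, this gives a connected bridgeless multigraph $H^*$. At a contracted node, the edges that lie in one block of $H^*$ form one part.

Below we \emph{designate} some vertices of $H^*$, each with three incident edges from one block. We also specify \emph{bundles}. These are sets of edges at a contracted node that are not cuts, and that are disjoint from each other and from the designated edges at that node.

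Give each block an $st$-numbering \cite{ET}. In this order and in its reverse, every vertex but the last has an edge to a later vertex. Of three designated edges, two point the same way. So one of the two orders gives a pair of forward designated edges to at least half of the vertices designated in the block. Use that order. Such a pair is not a cut, because a cycle through the third edge and one edge of the pair meets the pair once.

Sample $X$ by Lemma~\ref{lem:sample}, with the pairs and bundles as the given sets. In each block, fix a forward edge at every vertex that is not last and has no pair in the block. Add two copies of this edge if it is not in $X$. The result is a connected Eulerian multigraph spanning $H^*$.

At each contracted node $C$, insert a $T$-filling, where $T$ is the set of vertices of $C$ that meet $X$ an odd number of times. Each part is a cut, so $T$ consists of ports. Write the expected weight of the filling as
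\[
\tfrac43(L-1)+z-\tfrac13\varphi(C),
\]
and put $\varphi(C)=-2$ for an uncontracted node. If $j$ vertices are designated, the expected number of edges in $H^*$ that we use is at most $\frac23|E(H^*)|+\frac23(|V(H^*)|-1-j/2)$. The total expected weight is therefore at most
\[
\frac43(n-1)+\sum_Cz(C)+\frac13\Big(2k-\sum_C\varphi(C)-j\Big).
\]
It remains to ensure that $\varphi(C)$, plus the number of designations at $C$, is at least $\kappa(C)$.

We will use one further freedom. A contracted node with several parts is a cut vertex of $H^*$. Consider one part, with everything behind it, as one side and the rest as the other. The restrictions of $X$ to the two sides are even. We may \emph{couple} them so that two given events of probability $2/3$, one on each side, coincide. The distribution on each side is unchanged. Since all edges at any other node lie on one side, this does not disturb what has been arranged there.

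\medskip\noindent\emph{Rules (K1) and (K2).}
With no ports, the rim gives $\varphi=L-4$. With two ports $u,v$, bundle the edges of the open parts at $u$. Then $T=\{u,v\}$ with probability $2/3$, and $T=\emptyset$ otherwise. So $\varphi=\gamma(u,v)$, which is nonnegative and has the parity of $L$.

If there are two ports and at least two open parts, we may instead take one open part as a side, bundle the edges of open parts at $u$ separately on each side, and couple their parities. Then $T=\emptyset$ always, and $\varphi=L-4$.

With three ports, bundle at each port. Then $T$ is each of the three pairs with probability $1/3$. The three arcs have total length $L$, so \eqref{eq:fill} gives $\varphi\ge2$.

With at least four ports, each port has an edge of $H$ in the block containing the rim. Designate the port with this edge and its two rim edges. The total is at least $-2+4=2$.

\medskip\noindent\emph{Rule (K3).}
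The calculations for two or three ports apply without bundles, because single edges determine $T$. If there are three ports, designate $C$ with its three edges to get $2+1$.

\medskip\noindent\emph{Rule (K4).}
Let $t$ be the end of $f$. We obtain $\varphi\ge2$ and one designation. If only one vertex $u$ of $W$ is a port, then $f$ determines $T$ and $\varphi=\gamma(u,t)\ge2$. Designate any three edges of the part of $f$. So assume that $W=\{u,v\}$ and both vertices are ports.

Suppose the part of $f$ has two edges at one of them, say $u$. Designate these two and $f$, and bundle the edges of the open parts at $v$. Each of $v,t$ is in $T$ with probability $2/3$. So for some $\pi\ge0$, the sets $\{v,t\},\{u,t\},\{u,v\},\emptyset$ have probabilities $\frac13+\pi,\frac13-\pi,\frac13-\pi,\pi$. Let $d\le L/2-1$ be the rim distance from $v$ to $t$. By \eqref{eq:fill}, the expected weight is at most
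\[
L+(\tfrac13+\pi)(d-2)+(\tfrac13-\pi)(L-d-4)\le\tfrac43L-2,
\]
which means $\varphi\ge2$.

Otherwise the part of $f$ has exactly one edge at each of $u,v,t$. Designate these. If no other part is open, we are in the case of three ports. If others are open, bundle their edges at $v$, and couple the parity of this bundle with the designated edge at $v$. Then $v\notin T$, so $\varphi=\gamma(u,t)\ge2$.

\medskip\noindent\emph{Rule (K5).}
Let $\{u,v\}$ be the tie. Let the second part have one edge $f$ at $t$ and all others at $w$. Designate three edges of the second part. Bundle the edges of the first part at $u$, and couple their parity with $f$. Then $T=\{u,v\}\triangle\{w,t\}$ with probability $2/3$, and $T=\emptyset$ otherwise. For $\varphi\ge2$ it suffices to use weight at most $3L/2-3$ in the first event.

If $w$ and $t$ lie on a common arc from $u$ to $v$, there is a $T$-join with at most $L/2-1$ edges, which suffices as $L\ge6$. Otherwise take a $T$-join with at most $L/2$ edges. It consists of two arcs. Double it, and delete both copies of one edge in each arc. The weight is at most $3L/2-4$. The result has two components, one containing $u$ and the other $v$. But in the final multigraph, the edges on the side of the first part have odd degree only at $u$ and $v$. They therefore contain a path joining the two components.

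\medskip
To derandomize, split $H^*$ at the nodes where we coupled. The pieces form a tree. Each piece has polynomially many possible restrictions of $X$, and adjacent pieces must agree on one bit. The weight is a sum of functions of these restrictions, since the filling at a coupled node depends on at most one edge. Dynamic programming finds an outcome whose weight is at most the expectation.
\end{proof}

\section{Choosing the edges between nodes}\label{sec:choose}

Define the \emph{demand} of a node by
\[
\rho(C)=\frac{10-L(C)-6z(C)}{10}.
\]
Always $\rho\le1/2$, and $\rho\le0$ if $z\ge1$ or $L\ge10$. We aim for $\sum_C(\kappa(C)-\rho(C))\ge2k$. We achieve this up to certain allowances, which are paid for in Section~\ref{sec:combine}.

\subsection{Small nodes}

Let $\mathcal G$ be the loopless multigraph obtained from $G$ by contracting the nodes. Choose a spanning tree of $\mathcal G$, and a \emph{root} node whose deletion leaves subtrees containing at most $n/2$ vertices of $G$ each.

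The node of a block of $\mathcal G$ closest to the root is its \emph{top}. The other nodes are its \emph{members}. Each nonroot node $C$ is a member of exactly one block. The edges of that block at $C$ are the \emph{own edges} of $C$, and their ends in $C$ are its \emph{own vertices}. Blocks with top $C$ are its \emph{child blocks}. Since $G$ is 2-vertex-connected, $C$ has at least two own vertices, and every block meets its top in at least two vertices.

The \emph{descendants} of a nonroot node $C$ are the nodes that it separates from the root. If there are none, $C$ is a \emph{leaf}. Let $K(C)$ be the union of $C$ and its descendants. Its boundary vertices are the own vertices of $C$. By the choice of the root, $|K(C)|\le n/2$. So (R3) gives $|K(C)|\le n_0+9$ whenever $L(C)\le9$.

Call a pair \emph{good} if $\gamma\ge3$, or if $\gamma=2$, $z\ge1$ and $\rho\le-1/5$.

\begin{lemma}\label{lem:small}
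Let $C$ be a nonroot node.
\begin{enumerate}[(a)]
\item Suppose the own vertices form a tie. If $C$ is a leaf, then $L\ge12$, and $\inn(C)\ge L$ when $L\le14$. If $L\le8$, then $C$ has exactly one descendant, which has at most five vertices.
\item If $L=5$, two own vertices form a proper pair. If moreover $C$ is a leaf, the proper pairs form a connected graph on the own vertices.
\item If $C$ is a leaf with $L\le6$, two own vertices form a good pair. If $L\le5$, there are two own edges at such a pair whose other ends are distinct vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\{u,v\}$ be the tie, and let $C$ be a leaf with $L\le14$. Suppose an edge $ab$ joins the interiors of the two arcs from $u$ to $v$. By symmetry, the subarcs from $u$ to $a$ and from $b$ to $v$ have total length at most $L/2$. Add $ab$ to the rim, double these subarcs, and delete both copies of one edge in each. This is a $\{u,v\}$-filling of weight at most $3L/2-3$, so the pair is proper. Hence there is no such edge, and Fact~\ref{fact:in}(a) gives $\inn(C)\ge L$. Since $\out(C)\le3L/2-2$, (R2) excludes $L\le10$. For $L=6$ or $8$, Fact~\ref{fact:in}(b) leaves at most five vertices for the descendants.

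(b) Pairs adjacent on the rim are proper. They connect the own vertices unless, for a labeling $u,a,v_1,v_2,b$ of the rim, the set of own vertices is $\{u,v_1\}$ or $\{u,v_1,v_2\}$. If no pair of own vertices is proper, we have the first set, and $u,a,v_1$ is a path of $G$. Fact~\ref{fact:in}(b) then shows that $C$ is a leaf. So it suffices to rule out a leaf in which $u$ forms an improper pair with every other own vertex. The two arcs from $u$ to $v_1$ in \eqref{eq:gamma} show that $z\le1$.

Let $z=0$. Then $\out(C)\le5$, so $\inn(C)\le3$ by (R2). Hence $v_2$ is an own vertex and $ab\in E$. The path $u,a,b,v_2,v_1$ makes $\{u,v_1\}$ proper.

Let $z=1$. Now a filling of weight at most five makes a pair proper. If $v_2$ is an own vertex, the rim edge $v_1v_2$ must stand for a path through $a$, $b$ or $u$. The walks $u,b,v_2,a,v_1$ and $u,a,v_1,b,v_2$ and $u,b,v_2,u,a,v_1$ settle these three cases. If $v_2$ is not an own vertex, then $\out(C)\le6$ forces $\inn(C)=4$. So there is either a Hamilton path of $G[C]$ from $u$ to $v_1$, or a 4-cycle through the interior vertices and one boundary vertex. In the latter case, a walk of length at most four starts at that boundary vertex, covers the cycle and ends at $a$. One more edge reaches the other boundary vertex.

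(c) Let $L=6$. If $z\ge1$, all pairs are good, so let $z=0$. The ends of a Hamilton path form a good pair, so we may assume that no two own vertices are adjacent on the rim. If there are only two own vertices, they form a proper pair by (a). Then $\out(C)\le6$ and $\inn(C)\ge5$, contrary to (R2). So the own vertices are $1,3,5$ on the rim $1,\dots,6$. As $\out(C)\le7$, (R2) forces an edge among $2,4,6$, say between $2$ and $4$. Then $3,2,4,5,6,1$ is a Hamilton path.

For $L\le5$ it is enough that the good pairs connect the own vertices. Indeed, if the required edges did not exist, all own edges would then end at one vertex, which would be a cut vertex. This settles $L=5$ by (b), and also $L=4$ with $z\ge2$, where all pairs are good.

Finally, let $L=4$ and $z=1$. The component of $Q$ is a triangle $abc$ with a doubled edge $ad$. Again the ends of a Hamilton path form a good pair. Suppose $d$ is adjacent to $b$ or $c$, so that $G[C]$ has a 4-cycle. Then the good pairs connect the own vertices, unless these are two opposite vertices and the other two are nonadjacent. That would give $\out(C)\le4\le\inn(C)$.

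Otherwise 2-connectivity makes $d$ and one of $b,c$, say $b$, own vertices. The pairs $\{d,b\}$ and $\{d,c\}$ are good. If all own edges at $b,c,d$ ended at one vertex $w$, then $K=C+w$ would have a spanning 5-cycle and $\out(K)\le5\le\inn(K)$. This contradicts (R2).
\end{proof}

\subsection{The construction in one block}

We process the blocks from the bottom up. For each block $B$ we build an \emph{ordinary} solution and a \emph{forced} solution. Each consists of a 2-edge-connected spanning multigraph $H_B$ in $B$, together with a solution for every child block of a member. These are the ordinary solutions unless we say otherwise. The forced solution has an open part at the top of $B$. Let $k_B$ be $|H_B|$ minus the number of members.

A member is \emph{supported} if the ordinary solution of one of its child blocks has an open part at it. A member is \emph{rigid} if it is unsupported and its own vertices form a tie. Phase~2 below attaches a leaf with at most five vertices, when it is the only member of its block, at two distinct vertices of the top. Lemma~\ref{lem:small}(a) therefore implies that
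\begin{equation}\label{eq:rigid}
\text{every rigid node has $L\ge10$.}
\end{equation}

Some nodes will receive an \emph{allowance} $a(C)$; for all others $a(C)=0$. The \emph{value} of a member is $\nu(C)=\kappa(C)-\rho(C)+a(C)$, reduced by $3/2$ if we use the forced solution for one of its child blocks.

\begin{lemma}\label{lem:block}
In the construction below, the values of the members sum to at least $2k_B$ for the ordinary solution, and to at least $2k_B-3/2$ for the forced solution.
\end{lemma}

We give the construction and the proof together. Every increase of $k_B$ by one must be paid for with value $2$.

\subsubsection*{Phase 1: Ears}

Let $R$ initially contain only the top. An \emph{ear} is a path of one or more nodes of $B$ outside $R$, together with two distinct edges joining its first and last nodes to $R$. Adding an ear puts its edges into $H_B$ and its nodes into $R$, and raises $k_B$ by one.

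Every node on an ear will end with value at least $1/2$. For odd $L$ this follows from (K1). An ear node is \emph{secure} if its two ear edges end at a proper pair, or if it is supported, $L\ge6$, and they end at distinct vertices. By (K2), a secure node has value at least $3/2$.

An ear node with even $L$ that is neither secure nor rigid is \emph{needy}. We give it a \emph{home} $W$. If it is supported, its two ear edges have a common end $w$, and $W=\{w\}$. If it is unsupported, $W$ is the tie containing the ends of its ear edges if such a tie exists, and their common end otherwise. A \emph{request} of a needy node is an own edge that ends outside its home. Every needy node has a request.

Suppose one part at a needy node contains both a request and an edge ending in its home. Then (K2) applies. We now call the node secure instead of needy, and its guaranteed value rises by $1$.

Throughout Phase~1, all edges of $H_B$ at a needy node end in its home. Whenever we add a request, it joins a part containing an edge that ends in the home, and so the node becomes secure.

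For the forced solution, begin with any ear whose ends are distinct vertices of the top. Its nodes pay at least $1/2$, which accounts for the permitted loss of $3/2$. Then, for either solution, repeatedly take a component $K$ of $B-R$ and apply the appropriate case.

\medskip\noindent\textbf{Case (i):} $|K|\ge2$, and a request of a needy node $A$ enters $K$.
Add an ear with at least two nodes whose first edge is a request of $A$ and whose last edge is not. Such an ear exists. Some edge from $R$ to $K$ is not a request of $A$, because $B-A$ is connected. Moreover, the edges from $R$ do not all enter the same node of $K$, because $B$ has no cut node. The new nodes pay at least $1$, and $A$ pays $1$.

\medskip\noindent\textbf{Case (ii):} $|K|=1$, and requests of two different needy nodes enter $K$.
Add the ear formed by these requests. Each of the two nodes pays $1$.

\medskip\noindent\textbf{Case (iii):} $|K|=1$ otherwise.
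Call the node a \emph{single}. Put it into $R$, but postpone its edges. All its neighbors in $B$ are already in $R$, so at most one needy node will ever have a request to it.

\medskip\noindent\textbf{Case (iv):} $|K|\ge2$, and no request enters $K$.
If possible, add an ear with at least two nodes, one of which is secure or is a nonleaf with $L=5$. In the latter case, give one such node the allowance $1$. That node has value at least $3/2$, so the ear is paid for. We can search for the ear by trying each node and each pair of its own edges, and solving a flow problem.

If there is no such ear, attach all nodes of $K$ to $R$ by a tree of doubled edges, and put them into $R$. No further edge will be added at these nodes. By the next claim and (K1), each has value at least $L-4-\rho\ge2$, which pays for its doubled edge.

\begin{claim}
If there is no such ear, every node $C$ of $K$ is unsupported and has $L\ge7$.
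\end{claim}

\begin{proof}
Call two own vertices of $C$, possibly equal, \emph{linked} if an ear with at least two nodes enters and leaves $C$ at them. A linked pair exists, because $K$ together with the contracted set $R$ is 2-connected.

If $u,v$ are linked, every own vertex $t$ is linked to $u$ or to $v$. To see this, leave $C$ by an edge at $t$, and continue in $B-C$ until first reaching $R$ or the ear. This path can replace one side of the ear so that at least two nodes remain.

In particular, some distinct $u,v$ are linked. By assumption, all linked pairs of distinct vertices are improper, and $C$ is either unsupported with $L\ge6$ or a leaf with $L=5$. If $L$ is even, a third own vertex would give a proper linked pair. So $C$ is rigid, and \eqref{eq:rigid} applies.

If $L=5$, the linked pairs of distinct vertices form a subgraph of the 5-cycle of pairs at rim distance two. Each of its edges dominates all own vertices, so it is a star. Its center forms an improper pair with every other own vertex. This contradicts Lemma~\ref{lem:small}(b).
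\end{proof}

To finish Phase~1, add edges that are requests at both ends, as long as any exist. The two ends pay $1$ each.

\subsubsection*{Phase 2: Singles}

Attach each single by two edges, using the first option that applies.
\begin{enumerate}
\item If two own vertices form a good pair, use own edges at such a pair, with distinct other ends if possible.
\item If the single is unsupported and $L\ge7$, use two copies of an own edge.
\item Use own edges at a proper pair if there is one, and at two distinct vertices otherwise.
\end{enumerate}
Give each nonleaf single the allowance $\max\{\rho,0\}$.

Every single now has $\kappa\ge2$. For option~3, note that a proper pair exists unless the node is supported with $L\ge6$, by Lemma~\ref{lem:small}(b) and \eqref{eq:rigid}. Hence a nonleaf single has value at least $2$. A leaf uses option~1 or~2, by Lemma~\ref{lem:small}(c). By (K3) or (K1), its \emph{surplus} $\sigma=\nu-2$ satisfies
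\begin{equation}\label{eq:surplus}
\sigma\ge\tfrac15\qquad\text{and}\qquad\sigma+\tfrac12z\ge\tfrac12.
\end{equation}
So each single pays for itself. Under options~1 and~3, these bounds survive the addition of a third edge.

\subsubsection*{Phase 3: The remaining needy nodes}

Let $A$ be needy. If exactly one of the two edges of some single is a request of $A$, then $A$ has become secure. Otherwise, call a single a \emph{pendant} of $A$ if both of its edges are requests of $A$. All other edges of $H_B$ at $A$ end in its home.

Call the parts at $A$ that come from pendants or child blocks \emph{fixed}. The treatment of other nodes will not change them. If two ports of $A$ form a proper pair, or two fixed parts are open, then (K2) applies and will continue to apply. In that case we do nothing. Otherwise we \emph{repair} $A$ as follows.

If $A$ has a pendant, choose one, taking the one with an open part if it exists, and let $f$ be one of its edges. If $A$ has no pendant, let $f$ be any request of $A$. Let $D$ be the node at the other end of $f$.
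\begin{itemize}
\item If $D$ is a pendant of $A$, or a single attached by option~2, \emph{reroute} it: replace its two edges by $f$ and an own edge $e$ to a node other than $A$. Such an edge exists because $B-A$ is connected.
\item Otherwise add $f$ to $H_B$.
\end{itemize}

Each single is involved in at most one repair, by Case~(iii). At any other needy node, the new edges end in the home, by Case~(iii) and the last step of Phase~1. The removed edges belong to no open part at a node other than $A$ and $D$, so all other uses of (K2) remain valid.

Consequently, after all repairs, the part of $f$ at $A$ consists of $f$ and at least two edges that end in the home. If $A$ is unsupported, none of its fixed parts is open, and (K4) applies. If $A$ is supported, its only other open part comes from a child block and ends at a tie, and (K5) applies. So $\kappa(A)\ge3$, and the value of $A$ exceeds the promised $1/2$ by at least $2$.

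This excess pays for the added edge or for the rerouted single. In the latter case we still need $\nu(D)\ge0$. This follows from (K1) and the allowance, unless $D$ is a leaf with $z=0$ and $L\in\{6,8\}$. For such a leaf, $\kappa(D)\ge2$ provided that the ends of $e$ and $f$ in $D$ do not form a tie. If $D$ used option~1, it was a pendant whose edges had distinct ends in $D$, and we choose $f$ among them to avoid a tie. If it used option~2, then $L=8$ and no two own vertices form a good pair. By \eqref{eq:gamma} there are only two own vertices, and by Lemma~\ref{lem:small}(a) they do not form a tie.

\subsubsection*{Phase 4: Rigid ear nodes}

Let $C$ be a rigid ear node. Then $\rho\le0$ by \eqref{eq:rigid}. If $C$ is a leaf, then $L\ge12$. Give it the allowance $3/10$ when $L\le14$; its value is then at least $1/2$ for every $L$. If $C$ is not a leaf and has no ports, (K1) suffices. Otherwise, use the forced solution for one of its child blocks. Then $C$ has two open parts, and its value is at least $2-3/2$.

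\medskip
Every ear node now has the value promised for it. This proves Lemma~\ref{lem:block}. \qed

\section{Combining the two tours}\label{sec:combine}

Let $H$ be the union of the ordinary solutions for the blocks at the root. Then $k=\sum_Bk_B$. If a leaf $C$ is the only member of a block whose ordinary solution is used, it is a single that no repair affects. Let $\sigma(C)$ be its surplus \eqref{eq:surplus}, and put $\sigma(C)=0$ for all other nodes. When we sum Lemma~\ref{lem:block} over the blocks, the terms $3/2$ cancel. The root has $\kappa-\rho\ge-1/2$. We obtain
\begin{equation}\label{eq:total}
\sum_C\kappa(C)-2k\ \ge\ \sum_C\rho(C)-\sum_C\big(a(C)-\sigma(C)\big)-\frac12.
\end{equation}

Let $\mathcal T$ be the set of nonleaves with positive allowance that are not descendants of another such node. Each $C\in\mathcal T$ has $L\le9$. So the sets $K(C)$, for $C\in\mathcal T$, have bounded size. They are also disjoint.

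For our first tour, replace $Q$ on each of these sets by an optimal tour of $G[K(C)]$. Then connect the components by doubled edges. Write $\bar z=\sum_Cz(C)$. The length of this tour is
\begin{equation}\label{eq:t1}
t_1=n+\bar z+2(q-1)-s,
\end{equation}
where $s\ge0$ is the total saving from the replacements. The next lemma charges the allowances to this saving and to the excess of $\OPT$ over $n$.

\begin{lemma}\label{lem:allow}
$\sum_C\big(a(C)-\sigma(C)\big)\le\frac12(s+\OPT-n+1)$.
\end{lemma}

\begin{proof}
An optimal tour $O$ has cyclomatic number $\OPT-n+1$. This is at least the sum of the cyclomatic numbers of any edge-disjoint subgraphs of $O$.

A node with positive allowance outside the sets $K(C)$, $C\in\mathcal T$, is a rigid leaf with $L\le14$. By Lemma~\ref{lem:small}(a), $O$ has at least $L$ edges inside it. These edges have cyclomatic number at least one, which pays for the allowance $3/10$.

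Now let $C\in\mathcal T$ have $m$ descendants, and let $z'$ be the sum of $z$ over them. Put $K=K(C)$ and $h=\lfloor L(C)/2\rfloor-1$. Let $s_C\ge0$ be the saving on $K$. Let $\mu$ be the cyclomatic number of the edges of $O$ that meet descendants of $C$.

These edges connect every vertex of $K\setminus C$ to $C$ and give it even degree. Add rim edges of $C$ to obtain a connected multigraph with $|K|-1+\mu$ edges. Then correct the parities with at most $h+1$ further rim edges. This shows that $\OPT(G[K])\le|K|+z(C)+\mu+h$. Without the replacement we would have spent $|K|+z(C)+z'+2m$ edges on $K$. Hence
\[
s_C+\mu\ge\max\{0,\,2m+z'-h\}.
\]
We must show that $(s_C+\mu)/2$, plus the surpluses in $K$, is at least the sum of the allowances in $K$. Note that $C$ is not rigid. Its allowance is at most $1$ for $L=5$, at most $2/5$ for $L\in\{6,7\}$, and at most $1/5$ for $L\in\{8,9\}$.

If $m=1$, the descendant has no allowance and satisfies \eqref{eq:surplus}. In the three ranges of $L$, the available amount is at least $1$, $1/2$ and $1/5$, respectively.

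Let $m\ge2$. Since $a(C)+h/2\le17/10$, it suffices to show that
\[
\sum_D\Big(1-a(D)+\sigma(D)+\tfrac12z(D)\Big)\ge\frac{17}{10},
\]
where $D$ ranges over the descendants. Each term is nonnegative, and the term of a leaf is at least $7/10$. Choose a block below $C$ all of whose members are leaves.
\begin{itemize}
\item If its forced solution is used, its top is a rigid descendant with no allowance. The top and one member contribute at least $1+7/10$.
\item If its ordinary solution is used and it has at least two members, its construction began with Case~(iv). So some member has no allowance. Together with a second member, it contributes at least $1+7/10$.
\item Otherwise its only member contributes at least $3/2$, by \eqref{eq:surplus}. Any other descendant contributes at least $1/2$ unless its allowance is $1$. In that case another node of its ear does.\qedhere
\end{itemize}
\end{proof}

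\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t_2$ be the length of the tour given by Theorem~\ref{thm:sample}. We have $\sum_C\rho(C)=q-n/10-3\bar z/5$. So \eqref{eq:total} and Lemma~\ref{lem:allow} give
\[
t_2\le\frac{41}{30}\,n+\frac65\,\bar z-\frac q3+\frac{s+\OPT-n}{6}.
\]
Combine this with \eqref{eq:t1}. The terms in $q$ and $s$ cancel:
\[
\min\{t_1,t_2\}\le\frac{t_1+6t_2}{7}\le\frac{46}{35}\,n+\frac{41}{35}\,\bar z+\frac5{35}(\OPT-n).
\]
By Theorem~\ref{thm:cover}, $\bar z\le\OPT-n+\eps n/2$. The shorter tour therefore has length at most $\frac{46}{35}\OPT+\eps n$. Lemma~\ref{lem:reduce} extends this to all connected graphs with error $2\eps n\le2\eps\OPT$. Rescaling $\eps$ finishes the proof.
\end{proof}

\section{Conclusions}

Graph-TSP can be approximated within a factor below $4/3$ on every graph, and in particular on subquartic graphs. The exponent of our running time grows very quickly as $\eps$ decreases. The result gives no new bound on the integrality gap of the subtour relaxation.

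We do not expect $46/35$ to be the limit of the method. If one could always choose $H$ with $\sum_C\kappa(C)\ge2k+q-\bar z-O(1)$, the same two tours would give $9/7+\eps$. We have not proved a bound of this strength. Our construction guarantees a gain of only $1/2$ per node on ears with two nodes, and it loses further at long nodes that are entered and left at opposite vertices.

\end{document}
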